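\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\newcommand\PP{\mathbb P}
\newcommand\CC{\mathbb C}
\newcommand\oo{\mathcal O}
\newcommand\E{\mathcal E}
\newcommand\pos[1]{\langle #1\rangle}

\begin{document}
\title{On threefolds in $\PP^6$ not of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, apart from finitely many families, a smooth threefold in $\PP^6$ which is not of general type lies on a hypersurface of degree at most $8$. The conjectured boundedness of such threefolds follows inside every irreducible hypersurface of degree at least $9$ and inside every fourfold, whatever their singularities.
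\end{abstract}
\maketitle

\section{Introduction}
A set of smooth connected subvarieties of complex projective space is called \emph{bounded} if their degrees are bounded, or equivalently if they form finitely many families. Ellingsrud and Peskine \cite{EP} proved that the surfaces in $\PP^4$ which are not of general type are bounded. The same holds for threefolds in $\PP^5$ by Braun, Ottaviani, Schneider and Schreyer \cite{BOSS}, and for $n$-folds in $\PP^N$ with $N\le 2n-2$ by Schneider \cite{S}. It is expected to hold whenever $N\le 2n$.

Here we study the remaining case in dimension three, that of $X\subset\PP^6$. The closest earlier results are those of Sabatino \cite{Sa}, for threefolds with a ruled hyperplane section, and of Aprodu and Toma \cite{AT}, for rationally connected threefolds whose hyperplane section has $K^2\le 9$. Their main theorems assume in addition that $X$ lies on no fourfold of degree at most $15$, respectively $34$. We make neither kind of assumption. Our main result is:

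\begin{thm}\label{main}
There is an integer $d_0$ such that every smooth threefold $X\subset\PP^6$ of degree at least $d_0$ either is of general type or lies on a hypersurface of degree at most $8$.
\end{thm}

Let $V=\{P=0\}$ be a hypersurface of least degree $s$ containing $X$. It is integral, and it is smooth at the generic point of $X$. For a form $g$ not divisible by $P$, let $\ord g$ be its order in the two-dimensional regular local ring $\oo_{V,X}$. Put
\[ T=\sup_g \frac{\ord g}{\deg g}. \]
In Section \ref{secprop} we dispose of the threefolds with large $T$.

\begin{prop}\label{second}
For each $\varepsilon>0$, the smooth threefolds in $\PP^6$ which are not of general type and satisfy $sT\ge\varepsilon$ are bounded.
\end{prop}

The theorem is proved in Section \ref{secthm} by counting the forms on $V$ according to their leading terms along $X$. These leading terms are sections of a line bundle on a $\PP^2$-bundle over a blow-up of $X$, and this $\PP^2$-bundle is fibred in curves over the Grassmannian of lines in $\PP^3$. We bound the volume of the line bundle by an inequality for the planes in the Grassmannian, which is proved in the Appendix. The double point formula turns the bound into $s<9$.

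Our motivation is the following conjecture (see \cite{AT}).

\begin{conj}\label{conj}
The smooth threefolds in $\PP^6$ which are not of general type are bounded.
\end{conj}

We do not prove it in full: threefolds on hypersurfaces of degree at most $8$ remain to be treated. The cases that we do obtain are listed in Section \ref{secconj}.

\section{Preliminaries}
Let $H$, $K$, $N$ and $d=H^3$ be the hyperplane class, the canonical class, the normal bundle and the degree of $X\subset \PP^6$. The bundle $N(-1)$ is globally generated. We set
\[ A=c_1(N(-1))=K+4H,\qquad F=c_2(N(-1)),\qquad k=AH^2,\qquad \mu=k/d,\qquad f=FH. \]
Pull-backs by birational morphisms are omitted from the notation.

\begin{lemm}\label{num}
{\rm(1)} The class $dH-A$ is nef, and $F\cdot S\le d\,H^2\cdot S$ for every effective divisor $S$.

{\rm(2)} If $X$ is not of general type, then $A^3\le 12A^2H$ and $d^2\le 7f+26k+21d$.
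\end{lemm}

\begin{proof}
Write $c(T_X)^{-1}=1+K+s_2+s_3$. Then $F=s_2+5KH+10H^2$.

(1) The double point classes of general projections of $X$ to $\PP^4$ and $\PP^5$ are $dH-A-H$ and $dH^2-F-AH-H^2$ \cite[Thm.~9.3]{F}. Each is obtained by pulling back a Schubert class under the secant map $\mathrm{Bl}_\Delta(X\times X)\to G(1,6)$ and pushing forward to $X$. By Kleiman's transversality theorem, both are non-negative on effective cycles.

(2) We use Siu's criterion: if $B,B'$ are nef on an $n$-fold and $B^n>nB^{n-1}B'$, then $B-B'$ is big \cite[Thm.~2.2.15]{L}. Applied to $K=A-4H$, it gives the first inequality.

By \cite{CP}, a projective manifold is of general type if a tensor power of its cotangent bundle contains a big line bundle. So the tautological class $\zeta$ on $\PP(\Omega_X)$ is not big. Since $\zeta+2H$ is nef, we get $(\zeta+2H)^5\le 10H(\zeta+2H)^4$, which reads $s_3\le 40k$. Finally, the self-intersection formula gives
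\[ d^2=c_3(N)=s_3+7s_2H+21KH^2+35d=s_3+7f-14k+21d.\qedhere \]
\end{proof}

Global generation and the Hodge index theorem give $f\le A^2H\le\mu^2d$. Hence, if $X$ is not of general type,
\begin{equation}\label{mu} d\le 7\mu^2+26\mu+21. \end{equation}
The Hilbert function of a variety $Y$ of dimension $n$ satisfies $h_Y(m)\le\deg Y\cdot\binom{m+n}{n}$ \cite{C}. Taking $m=s-1$, we find
\begin{equation}\label{hilb} s^3=O(d),\qquad s^2=O(\deg W)\quad\text{for every fourfold } W\supset X. \end{equation}

We shall bound Hilbert functions by the classical device of expanding along a subvariety (cf.~\cite{H}). The next lemma takes care of singularities of the ambient variety.

\begin{lemm}\label{lead}
Let $Y\subset\PP^6$ be a variety containing $X$ and smooth at its generic point, and let $X'\to X$ be a birational morphism from a smooth projective variety. Let $\E$ be a vector bundle on $X'$, identified generically with $N_{X/Y}(r)$. Suppose that $\E$ is generated by global sections which are the normal components of derivations of degree $r$ of the homogeneous coordinate ring of $Y$. Then the forms of degree $m$ on $Y$ of order at least $j$ along $X$, modulo those of higher order, embed in $H^0(X',\Sym^j\E^\vee\otimes\oo(m+jr))$.
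\end{lemm}

\begin{proof}
The leading term of such a form $g$ is a rational section of this bundle. Its value on $j$ of the generating sections is the restriction to $X$ of the form $\partial_1\cdots\partial_jg$. So it has no poles.
\end{proof}

We recall some facts on volumes from \cite{BFJ} and \cite{ELMNP}. Let $Y$ be a smooth projective $n$-fold. For real divisor classes we write $\alpha\le\beta$ if $\beta-\alpha$ is pseudo-effective. For curve classes we write $C\succeq C'$ if $(C-C')\cdot S\ge0$ for all prime divisors $S$.
\begin{itemize}
\item The volume is of class $C^1$ on the big cone, with differential $n\pos{\alpha^{n-1}}$ at $\alpha$. The curve class $\pos{\alpha^{n-1}}$ is $\succeq0$, and its degree on a nef class increases with $\alpha$.
\item For $\alpha$ big and rational and $S$ prime, $\pos{\alpha^{n-1}}\cdot S$ is the restricted volume $\vol_{Y|S}(\alpha)$. It is the supremum of the numbers $B^{n-1}$, where $mB$ is the moving part, on a resolution of $S$, of the restriction of $|m\alpha|$ to $S$.
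\item We have $\pos{\alpha^{n-1}}\cdot S>0$ exactly when $S$ is not contained in the augmented base locus $\mathbf B_+(\alpha)$. On the convex cone of such $\alpha$, the $(n-1)$-st root of this number is concave.
\end{itemize}

\begin{lemm}\label{segment}
Let $\alpha\le\beta$ be big classes on a smooth projective threefold, let $C$ be a curve class, and let $a,b>0$. If $\pos{\alpha^2}\succeq a^2C$ and $\pos{\beta^2}\succeq b^2C$, then
\[ \vol\beta-\vol\alpha\ge(a^2+ab+b^2)\,C\cdot(\beta-\alpha). \]
\end{lemm}

\begin{proof}
Put $\alpha_t=(1-t)\alpha+t\beta$. Then $\pos{\alpha_t^2}\succeq((1-t)a+tb)^2C$. Indeed, on a prime divisor $S$ this follows from concavity if $C\cdot S>0$, and it is trivial otherwise. Intersect with $3(\beta-\alpha)$ and integrate over $t\in[0,1]$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{secthm}
Suppose that there is a sequence of threefolds $X$, not of general type, with $s\ge9$ and $d\to\infty$. The symbols $o$ and $O$ refer to this sequence, and we take $d$ large. By Proposition \ref{second}, whose proof does not use this section, $sT\to0$.

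\subsection{The normal bundle of $X$ in $V$}
The differential of $P$ is a non-zero map $N(-1)\to\oo_X(s-1)$. On a smooth blow-up $X'$ of $X$ its image is a globally generated line bundle $M$, and $(s-1)H-M$ is effective. Put
\[ \E=\ker(N(-1)\to M)\otimes M. \]
This is a rank two quotient of $\bigwedge^2(N(-1))$, and generically it equals $N_{X/V}(s-2)$. It is generated by $\bigwedge^2\CC^7$, that is, by the normal components of the derivations
\begin{equation}\label{ham} (\partial_aP)\,\partial_b-(\partial_bP)\,\partial_a,\qquad 0\le a<b\le 6. \end{equation}
Its Chern classes are $A':=c_1(\E)=A+M$ and $c_2(\E)=F+M^2$. Lemma \ref{lead} gives
\begin{equation}\label{count}
h_V(m)\le\sum_{0\le j\le Tm}h^0(X',\Sym^j\E^\vee\otimes\oo(m')),\qquad m'=\lfloor(1+sT)m\rfloor .
\end{equation}

\begin{lemm}\label{small}
We have $sk=o(d^2)$, $s^2d=o(d^2)$ and $(1-o(1))\,d^2/7\le f\le d^2$. Moreover $(A'^2-c_2(\E))H>0$, and
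\[ c:=\frac{A'\,c_2(\E)}{(A'^2-c_2(\E))\,H}=O(s). \]
\end{lemm}

\begin{proof}
We claim that the global sections of $\Sym^j\E^\vee\otimes\oo(m')$ generate a subsheaf of rank at most $2m'/\mu+1$. On a general curve section, $\E$ is globally generated of degree at least $\mu d$. If it is semistable there, sections exist only for $j\le2m'/\mu$. Otherwise it has a line subbundle of degree greater than $\mu d/2$, with quotient of non-negative degree. The Harder--Narasimhan quotients of $\Sym^j\E^\vee\otimes\oo(m')$ are then line bundles of degrees at most $(m'-i\mu/2)d$, for $0\le i\le j$. This proves the claim.

Since $\Sym^j\E^\vee$ is contained in a trivial bundle, our subsheaf embeds in a sum of at most $2m'/\mu+1$ copies of $\oo(m')$. Letting $m\to\infty$ in (\ref{count}), we get $s\mu\le40\,T(1+sT)^4d$. Thus $sk=o(d^2)$. The next two assertions follow from (\ref{hilb}) and Lemma \ref{num}.

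Let $S$ be a general hyperplane section of $X$. Then $K_S^2=A^2H-6k+9d=(1+o(1))A^2H$ tends to infinity, so $S$ is of general type. By the Bogomolov--Miyaoka--Yau inequality,
\[ (A'^2-c_2(\E))H\ge A^2H-f=c_2(S)+2K_SH+3d\ge\tfrac13K_S^2\ge\tfrac14A^2H. \]
On the other hand, Lemma \ref{num}(2) gives
\[ A'c_2(\E)\le A'^3\le(A+sH)^3\le(12+3s)A^2H+3s^2k+s^3d=O(sA^2H).\qedhere \]
\end{proof}

\subsection{A fibration in curves}
Choose a general three-dimensional subspace $U\subset\bigwedge^2\CC^7$. The map $U\otimes\oo\to\E$ drops rank along a smooth curve $\Gamma=\bigcup\Gamma_i$ of class $A'^2-c_2(\E)$. Let $\tilde X$ be the blow-up of $X'$ along $\Gamma$, with exceptional divisors $E_i$. The kernel of the map defines a morphism
\[ \pi\colon\tilde X\to\Pi=\PP(U),\qquad h:=\pi^*\oo(1)=A'-\textstyle\sum E_i, \]
to the plane of one-dimensional subspaces of $U$. The bundle $\E_0=\pi^*(U\otimes\oo/\oo(-1))$ maps to $\E$ by a generic isomorphism.

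The class $\Phi=h^2$ of a general fibre of $\pi$ pushes forward to $c_2(\E)$. Hence $\Phi H=f+M^2H=f+o(d^2)$, and $\pi$ is surjective. Define a curve class on $X$ by
\[ F_1=F-c\,\nu_*(A'H),\qquad\text{where }\nu\colon X'\to X, \]
and put $f_1=F_1H$. By Lemmas \ref{num} and \ref{small},
\begin{equation}\label{f1}
dH^2\succeq F_1,\qquad f_1\ge(1-o(1))\,d^2/7,\qquad 0\le\Phi H-f_1=o(d^2).
\end{equation}

\begin{lemm}\label{strict}
If $S\subset X$ is a prime divisor with strict transform $\tilde S\subset\tilde X$, then $\Phi\cdot\tilde S\ge F_1\cdot S$.
\end{lemm}

\begin{proof}
Write $\tilde S=S'-\sum m_iE_i$, where $S'$ is the strict transform on $X'$. As $\E$ is globally generated, the universal degeneracy locus over the space of triples of sections is irreducible. So monodromy permutes the $\Gamma_i$ transitively, and the numbers $H\Gamma_i$ and $h^2E_i$ do not depend on $i$. From $h^3=0$ we get $\sum h^2E_i=A'c_2(\E)$, hence $h^2E_i=c\,H\Gamma_i$. Moreover $0\le hH\tilde S=A'HS'-\sum m_iH\Gamma_i$. Therefore
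\[ \Phi\cdot\tilde S=c_2(\E)S'-c\textstyle\sum m_iH\Gamma_i\ge F\cdot S-c\,A'HS'\ge F_1\cdot S.\qedhere \]
\end{proof}

Regard $\Pi$ as a plane in $\PP^3=\PP(U\oplus\CC)$, and let $Q$ be the Grassmannian of lines in $\PP^3$. Consider the fivefold
\[ Z=\{(x,\ell)\in\tilde X\times Q\mid\pi(x)\in\ell\} \]
with its projections $p\colon Z\to\tilde X$ and $q\colon Z\to Q$. It is the $\PP^2$-bundle of lines in $\E_0\oplus\oo$, and its divisor at infinity is $D=\{\ell\subset\Pi\}$. A general fibre of $q$ is disjoint from $D$ and is a copy of a general fibre of $\pi$; we denote its class by $\Phi$ as well. For $u\in\PP^3\setminus\Pi$, let $\Lambda_u\subset Q$ be the plane of lines through $u$, and let $\sigma$ be its class. Then $X_u=q^{-1}(\Lambda_u)$ is a section of $p$ disjoint from $D$, and these sections cover $Z\setminus D$.

For a real divisor class $\beta$ on $\tilde X$ put
\[ v(\beta)=\vol_Z(p^*\beta+D). \]
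Note that $v(\beta)>0$ if and only if $\beta$ is big. We have $p_*\oo(nD)=\bigoplus_{j\le n}\Sym^j\E_0^\vee$ and $\E^\vee\subset\E_0^\vee$. Since $T\le1$, the inequality (\ref{count}) yields
\begin{equation}\label{sv} s\le(1+sT)^5\,v(H). \end{equation}

\begin{lemm}\label{key}
Let $\beta$ be big, let $L=p^*\beta+D$, and let $t>0$. Suppose that $\pos{L^4}\cdot p^*S\ge2t^4\,\Phi\cdot S$ for every prime divisor $S\subset\tilde X$. Then:
\begin{enumerate}
\item $\pos{\beta^2}\succeq t^2\Phi$;
\item if also $v(\beta)\ge10t^4\,\Phi\cdot\beta$, then $\vol\beta\ge3t^2\,\Phi\cdot\beta$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) It suffices to show that
\[ (\pos{L^4}\cdot p^*S)\,(\Phi\cdot S)\le2\,(\pos{\beta^2}\cdot S)^2 \]
for every big $\beta$ and every prime $S$ with $\Phi\cdot S>0$. By continuity we may take $\beta$ rational. The fourfold $p^{-1}(S)$ has degree $\Phi\cdot S$ over $Q$. Let $mB$ be the moving part of the restriction of $|mL|$, on a resolution of this fourfold. By Kleiman's theorem, the preimage there of a general $\Lambda_u$ is birational to $X_u\cap p^{-1}(S)\simeq S$. Sections of $mL$ restrict on $X_u$ to sections of $m\beta$. Hence $q^*\sigma\cdot B^2\le\vol_{\tilde X|S}(\beta)$. Now apply Proposition \ref{planes}(1) and take the supremum over $m$.

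(2) A prime divisor $W\subset Z$ is numerically equivalent to $p^*W_0+jD$, where $j\ge0$ and where $W_0$, its restriction to a general $X_u$, is effective. As $\Phi\cdot D=0$, the hypothesis gives $\pos{L^4}\succeq2t^4\Phi$.

We approximate $L$ by multiplier ideals, as in the proof of Fujita's theorem by Demailly, Ein and Lazarsfeld (see \cite[\S\S11.2, 11.4]{L}). Choose a rational class $L'$ such that $L'-L$ is small and ample. There is a very ample divisor $G$ with the following property: for all sufficiently divisible $m$, if $\mathcal J=\mathcal J(\|mL'\|)$, then $\mathcal J\otimes\oo(mL'+G)$ is globally generated. Let $Y\to Z$ be a resolution with $\mathcal J\oo_Y=\oo_Y(-E)$, and consider the nef class
\[ B=L'+(G-E)/m. \]
By subadditivity, the base ideal of $|lmL'|$ is contained in $\mathcal J^l$. Multiplication by a general section of $lG$ therefore embeds $H^0(lmL')$ in $H^0(lmB)$. In particular $B^5\ge v(\beta)$.

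Let $W\subset Z$ be a prime divisor with $\Phi\cdot W>0$. Then $W\not\subset\mathbf B_+(L)$, so $\mathcal J$ is trivial at the generic point of $W$. The same embedding shows that the strict transform $\tilde W$ satisfies
\[ B^4\cdot\tilde W\ge\vol_{Z|W}(L')\ge\pos{L^4}\cdot W\ge2t^4\,\Phi\cdot W. \]
The exceptional divisors of $Y\to Z$ do not meet a general fibre of $q$. Thus $B^4\succeq2t^4\Phi$ on $Y$, and $\Phi\cdot E=0$.

Fix $0<t'<t$. When $L'+G/m$ is close to $L$, the number $\Phi\cdot B$ is close to $\Phi\cdot\beta>0$, so $B^5\ge10t'^4\,\Phi\cdot B$. For general $u$, Proposition \ref{planes}(2) gives
\[ 3t'^2\,\Phi\cdot B\le q^*\sigma\cdot B^3\le\vol\big((L'+G/m)|_{X_u}\big). \]
We conclude by letting $L'+G/m\to L$ and $t'\to t$.
\end{proof}

\subsection{The estimate of $v(H)$}
We descend from $H$ to $0$ through classes to which Lemma \ref{key} applies. The optimization below is related to the Zariski decomposition of curve classes of Lehmann and Xiao \cite{LX}.

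Fix $X$ and a small $\eta>0$. Put $t_i=i\eta$ and $\beta_0=H$. Given $\beta_{i-1}$, consider the maximum of
\[ v(\beta)-10t_i^4\,\Phi\cdot\beta \]
on the compact set $0\le\beta\le\beta_{i-1}$. If it is zero, put $\beta_i=0$ and stop. If it is positive, let $\beta_i$ be a point where it is attained.

In the second case $\beta_i$ is big, so we may differentiate in the direction $-S$ for any prime divisor $S$. This gives the hypothesis of Lemma \ref{key} with $t=t_i$. Hence
\begin{equation}\label{slope} \pos{\beta_i^2}\succeq t_i^2\,\Phi. \end{equation}
In particular $t_i^2\,\Phi H\le d$, so the process stops, say with $\beta_{r+1}=0$.

Put $x_i=\Phi\cdot\beta_i$. For $0\le i\le r$ we have
\begin{align*}
v(\beta_i)-v(\beta_{i+1})&\le10\,t_{i+1}^4\,(x_i-x_{i+1}),\\
\vol\beta_i-\vol\beta_{i+1}&\ge3\,t_i^2\,(x_i-x_{i+1}).
\end{align*}
The first inequality is the maximality of $\beta_{i+1}$. The second is trivial for $i=0$. It follows from Lemma \ref{segment} for $0<i<r$, and from Lemma \ref{key}(2) for $i=r>0$. Let $\tau$ be the non-increasing step function equal to $t_i$ on $(x_{i+1},x_i]$. Summing, we obtain
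\begin{equation}\label{sums}
v(H)\le10\int_0^{x_0}(\tau+\eta)^4,\qquad \vol\beta_i\ge3\int_0^{x_i}\tau^2.
\end{equation}

It remains to bound $\tau$. Set $\kappa=(d/3f_1)^{1/2}$ and $a=0.65\,\kappa$. Since $0.65^2<3/7$, it follows from (\ref{f1}) that $a^2\le1/d$ and $H^2\succeq a^2F_1$. Let $\lambda$ be the affine function on $[0,f_1]$ with $\lambda(0)=1.315\,\kappa$ and $\lambda(f_1)=a$. A direct computation gives
\begin{equation}\label{lambda}
3\int_x^{f_1}\lambda^2=(f_1-x)\big(\lambda(x)^2+\lambda(x)a+a^2\big),\qquad 3\int_0^{f_1}\lambda^2>d,\qquad\int_0^{f_1}\lambda^4<1.148\,f_1\kappa^4.
\end{equation}

\begin{lemm}\label{major}
We have $\tau\le1.315\,\kappa$ and $\int_0^{f_1}\tau^4\le\int_0^{f_1}\lambda^4$.
\end{lemm}

\begin{proof}
For $1\le i\le r$, let $\alpha_i\le H$ be the push-forward of $\beta_i$ to $X$. Pushing forward sections shows that $\vol\alpha_i\ge\vol\beta_i$, and that $\pos{\alpha_i^2}\cdot S\ge\pos{\beta_i^2}\cdot\tilde S$ for every prime $S\subset X$. By (\ref{slope}) and Lemma \ref{strict}, we get $\pos{\alpha_i^2}\succeq t_i^2F_1$. Since $\Phi\succeq0$, Lemma \ref{strict} also gives $F_1\cdot\alpha_i\le x_i$. Applying Lemma \ref{segment} to $\alpha_i\le H$ and using (\ref{sums}), we find that
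\begin{equation}\label{constraint}
3\int_0^x\tau^2+(f_1-x)\big(\tau(x)^2+\tau(x)a+a^2\big)\le d
\end{equation}
holds at the right endpoint of each non-empty interval $(x_{i+1},x_i]$ with $i\ge1$. If $t_i\ge a$, the left side is non-decreasing on this interval. So (\ref{constraint}) holds whenever $\tau(x)\ge a$.

Put $I(x)=\int_0^x(\tau^2-\lambda^2)$, and suppose that $I(x)>0$ for some $x<f_1$. Then $\tau(x)<\lambda(x)$: this is clear if $\tau(x)<a$, and otherwise it follows by comparing (\ref{constraint}) with (\ref{lambda}). Thus $I$ decreases wherever it is positive. As $I(0)=0$, we have $I\le0$ on $[0,f_1]$. Letting $x\to0$ gives the first assertion. Finally, $\tau^2+\lambda^2$ is positive and non-increasing, so integration by parts gives
\[ \int_0^{f_1}(\tau^4-\lambda^4)=\int_0^{f_1}(\tau^2+\lambda^2)\,dI\le0.\qedhere \]
\end{proof}

We insert Lemma \ref{major} into (\ref{sums}) and let $\eta\to0$. Since $x_0=\Phi H$ and $1.315^4<3$, the estimates (\ref{f1}) give
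\[ v(H)\le10\kappa^4\big(1.148\,f_1+3(\Phi H-f_1)\big)=(11.48+o(1))\,\frac{d^2}{9f_1}\le8.93+o(1). \]
By (\ref{sv}) we have $s<9$ for large $d$. This contradiction proves Theorem \ref{main}.

\section{The proof of Proposition \ref{second}}\label{secprop}
We show that $X$ is a divisor on a fourfold of small degree, and that it is numerically close to a hypersurface section of this fourfold. In codimension two this strategy goes back to \cite{EP}; see also \cite{EFG}.

Suppose that there is a sequence of threefolds, not of general type, with $sT\ge\varepsilon$ and $d\to\infty$. Implied constants may now depend on $\varepsilon$. By (\ref{mu}) and (\ref{hilb}), we have $\mu\to\infty$ and $s=o(\mu)$.

\subsection{A fourfold through $X$}
\begin{lemm}
There is a form $P'$ of degree $b=O(s)$ with $\ord P'=1$.
\end{lemm}

\begin{proof}
Take a form $g$ of order $j\ge1$ and of degree $m\le2sj/\varepsilon$. Let $\rho\colon\tilde V\to V$ be a resolution which is an isomorphism over the smooth locus, and put $\Delta=\frac3j\rho^*\mathrm{div}(g)$. By Nadel vanishing and Castelnuovo--Mumford regularity, the sheaf
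\[ \rho_*(\omega_{\tilde V}\otimes\mathcal J(\Delta))(n)\subset\omega_V(n)=\oo_V(s-7+n) \]
is globally generated for $n=\lfloor3m/j\rfloor+6$. In $\oo_{V,X}$ the divisor $\Delta$ has multiplicity $3$. So $\mathcal J(\Delta)$ is contained in the maximal ideal, but by the restriction theorem not in its fourth power \cite[\S\S9.3, 9.5]{L}.

We thus obtain a form of degree $O(s)$ and of order $1$, $2$ or $3$. The derivations (\ref{ham}) span the tangent spaces at the smooth points of the cone over $V$. Applying at most two of them, we reach order $1$.
\end{proof}

Let $W$ be the component of $V\cap\{P'=0\}$ containing $X$, and let $\delta=\deg W$. It is smooth at the generic point of $X$. Let $X'$ be a smooth blow-up of $X$ on which the Gauss map of $W$ becomes a morphism. On $X'$ the tangent spaces of $W$ extend to a subbundle $\mathcal T\subset T_{\PP^6}|_{X'}$, whose quotient $\mathcal Q$ is a rank two quotient of $N$. The bundle $\mathcal Q(-1)$ is globally generated; put $R=c_1(\mathcal Q(-1))$. The differentials of $P$ and $P'$ give a generic isomorphism $\mathcal Q\to\oo(s)\oplus\oo(b)$, so $(s+b-2)H-R$ is effective. Hence
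\begin{equation}\label{fsk} f=\big(AR-R^2+c_2(\mathcal Q(-1))\big)H\le ARH=O(sk). \end{equation}

\begin{lemm}\label{bezout}
We have $\delta\ge d/(\mu+1)$.
\end{lemm}

\begin{proof}
First, $d^2=c_3(N)=c_2(\mathcal Q)(A+H-R)\le c_2(\mathcal Q)(A+H)$. Let $S\in|A+H|$ be a general surface. The number $S\cdot W=\delta(k+d)$ is obtained by intersecting the zero section of $T_{\PP^6}|_S$ with the normal cone of the diagonal $S\subset S\times W$. One component of this cone is the image of $\mathcal T$ over $S$, and it contributes $c_2(\mathcal Q)(A+H)$. The other components contribute non-negatively, because $T_{\PP^6}$ is globally generated \cite[Ch.~12]{F}. So $d^2\le\delta(k+d)$.
\end{proof}

\subsection{The contradiction}
Put $r=s+b-3$. The Jacobian determinants of $(P,P',\,\cdot\,)$ with respect to three of the variables are derivations of degree $r$ of the coordinate ring of $W$. Contraction with $dP\wedge dP'$ identifies $\oo_X(A)=\bigwedge^3(N(-1))$ generically with $N_{X/W}(r)$. Under this identification, the normal components of our derivations are the sections coming from $\bigwedge^3\CC^7$, and these generate $\oo_X(A)$. By Lemma \ref{lead},
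\[ h_W(m)\le\sum_{j\ge0}h^0\big(X,\,mH-j(A-rH)\big). \]

Let $\mu_0=\mu-r=(1+o(1))\mu$, and let $t_0\le1/\mu_0$ be the largest $t$ such that $H-t(A-rH)$ is pseudo-effective. We let $m\to\infty$ and use the Khovanskii--Teissier inequality $\vol\alpha\le(\alpha H^2)^3/d^2$. This gives
\begin{equation}\label{delta}
\delta\le4\int_0^{t_0}d\,(1-t\mu_0)^3\,dt=\frac d{\mu_0}\big(1-(1-t_0\mu_0)^4\big).
\end{equation}
Comparing with Lemma \ref{bezout}, we see that $t_0\mu_0\to1$. Therefore $eH-A$ is pseudo-effective for
\[ e=r+1/t_0=(1+o(1))\mu. \]

By (\ref{delta}) we also have $k=O(d^2/\delta)$. Lemma \ref{num}(2) and (\ref{fsk}) give $d^2=O(sk)$, so $\delta=O(s)$. In view of (\ref{hilb}), both $s$ and $\delta$ are bounded. Lemma \ref{bezout} then gives $d=O(\mu)$. As $A$ and $dH-A$ are nef,
\[ e^3d-A^3=(eH-A)(e^2H^2+eHA+A^2)\le(e^2+ed+d^2)(e-\mu)d=o(\mu^3d). \]
Thus $A^3\ge(1-o(1))\mu^3d$. But $A^3\le12A^2H\le12\mu^2d$ and $\mu\to\infty$. This contradiction proves the proposition.

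\section{On the boundedness conjecture}\label{secconj}
We can now state the cases of Conjecture \ref{conj} which follow from our results. No condition is imposed on the singularities of the hypersurface or of the fourfold.

\begin{cor}
For every integer $n$ there is a constant $d(n)$ with the following property. A smooth threefold $X\subset\PP^6$ of degree at least $d(n)$ is of general type if it lies
\begin{enumerate}
\item on an integral hypersurface of degree $n\ge9$, or
\item on an integral fourfold of degree $n$.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose that $X$ is not of general type. In case (1) we may assume $s\le8$ by Theorem \ref{main}. The given hypersurface then does not contain $V$, so $T\ge1/n$. In case (2) the fourfold is set-theoretically an intersection of cones of degree $n$. One of them does not contain $V$, so again $T\ge1/n$. In both cases Proposition \ref{second} applies.
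\end{proof}

\begin{rem}
The constants in Lemma \ref{key} cannot be improved for an arbitrary morphism $\pi$. For $\tilde X=\PP^1\times\Pi$ and $\beta=\oo(1,1)$ we have $v(\beta)=10$, $\vol\beta=3$ and $\Phi\cdot\beta=1$. So even if the factor $1.148$ in (\ref{lambda}) could be replaced by $1$, the argument would only give $s\le70/9$. Further input is needed for hypersurfaces of degree at most $7$.
\end{rem}

\section{Appendix}
Let $Q$ be the Grassmannian of lines in $\PP^3$. We represent the class $\sigma$ by its $U(4)$-invariant form, which is the average of the currents of integration on the planes $\Lambda_u$, $u\in\PP^3$. Then $\sigma^2$ is a volume form of total mass $1$.

\begin{lemm}\label{point}
Let $\theta$ be a positive $(1,1)$-form at a point of $Q$, and let $t\ge0$. If $\theta^4\ge2t^4\sigma^2$, then $\sigma\wedge\theta^2\ge t^2\sigma^2$.
\end{lemm}

\begin{proof}
The tangent space is $\CC^2\otimes\CC^2$. The planes $\Lambda_u$ through the point have tangent spaces $a\otimes\CC^2$, where $a\in\PP^1$. View $\theta$ as a Hermitian matrix, normalized so that the identity matrix corresponds to the invariant form $\omega_Q$ in the Pl\"ucker class. Since $\omega_Q^4=2\sigma^2$ and $\sigma\wedge\omega_Q^2=\sigma^2$, we have
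\[ \theta^4=2\det(\theta)\,\sigma^2,\qquad\sigma\wedge\theta^2=\Big(\int_{\PP^1}\det(\theta|_{a\otimes\CC^2})\,da\Big)\sigma^2, \]
where $da$ is the invariant probability measure. Fischer's inequality says that
\[ \det\theta\le\det(\theta|_{a\otimes\CC^2})\det(\theta|_{a^\perp\otimes\CC^2}). \]
By the inequality of arithmetic and geometric means, the integral is at least $(\det\theta)^{1/2}\ge t^2$.
\end{proof}

To integrate this inequality we choose a suitable K\"ahler form, as in Demailly's proof of the Khovanskii--Teissier inequalities \cite{D}. In dimension four the form is provided by Yau's theorem \cite{Y}. In dimension five we use the following special case of the numerical criterion of Fang and Ma.

\begin{thm}[{\cite[Thm.~1.10]{FM}}]\label{FM}
Let $(Y,\rho)$ be a connected compact K\"ahler manifold of dimension five. Let $\Theta$ be a smooth closed real $(4,4)$-form with $\Theta\ge\eta\rho^4$ for some $\eta>0$. Let $B$ be a K\"ahler class such that $B^5\ge\Theta\cdot B$, and $5B^4\cdot W>\Theta\cdot W$ for every prime divisor $W$. Then $B$ contains a K\"ahler form $\omega$ such that $\omega^5-\Theta\wedge\omega$ is a non-negative constant multiple of $\rho^5$.
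\end{thm}

\begin{prop}\label{planes}
Let $q\colon Y\to Q$ be a surjective morphism from a smooth projective variety, and let $B$ be a nef class on $Y$.
\begin{enumerate}
\item If $\dim Y=4$, then $B^4\cdot\deg q\le2\,(q^*\sigma\cdot B^2)^2$.
\item Suppose that $\dim Y=5$. Let $\Phi=q^*\sigma^2$ be the class of a general fibre, and let $t>0$. If $B^4\succeq2t^4\Phi$ and $B^5\ge10t^4\,\Phi\cdot B$, then $q^*\sigma\cdot B^3\ge3t^2\,\Phi\cdot B$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a K\"ahler form $\rho$ on $Y$.

(1) By continuity we may assume that $B$ is K\"ahler. Let $\eta>0$. By Yau's theorem, $B$ contains a K\"ahler form $\omega$ with
\[ \omega^4=2t^4(q^*\sigma^2+\eta\rho^4),\qquad\text{where }2t^4=\frac{B^4}{\deg q+\eta\int\rho^4}. \]
Lemma \ref{point} gives $q^*\sigma\wedge\omega^2\ge t^2q^*\sigma^2$ on the dense open set where $q$ is \'etale. Integrate and let $\eta\to0$.

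(2) We may assume that $\Phi\cdot B>0$. Fix $0<t'<t$. For small $\epsilon>0$, Theorem \ref{FM} applies to the class $B+\epsilon\rho$ and the form $\Theta=10t'^4q^*\sigma^2+\epsilon^4\rho^4$. We obtain a K\"ahler form $\omega$ in this class with
\[ \omega^5\ge10t'^4\,q^*\sigma^2\wedge\omega. \]
At a point where $q$ is a submersion, split the tangent space into $\ker dq$ and its $\omega$-orthogonal complement, and identify the latter with the tangent space of $Q$. Write accordingly $\omega=\omega_0+\theta$. Then
\[ \omega^5=5\,\omega_0\wedge\theta^4,\qquad q^*\sigma\wedge\omega^3=3\,\omega_0\wedge\sigma\wedge\theta^2,\qquad q^*\sigma^2\wedge\omega=\omega_0\wedge\sigma^2. \]
So $\theta^4\ge2t'^4\sigma^2$, and Lemma \ref{point} gives $q^*\sigma\wedge\omega^3\ge3t'^2\,q^*\sigma^2\wedge\omega$. Integrate, then let $\epsilon\to0$ and $t'\to t$.
\end{proof}

\end{document}
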